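\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\Sing}{Sing}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newtheorem{example}[theo]{Example}
\newtheorem{conv}[theo]{Convention}

\begin{document}

\title{Unirationality of all smooth quintics in Morin's range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a quintic hypersurface over a field of characteristic zero is unirational
as soon as its smooth locus contains a $3$-plane. It follows that every smooth complex or real
quintic of dimension at least $16$ is unirational. This removes the generality assumption
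from Morin's theorem of 1938 without any loss in the dimension.
\end{abstract}

\maketitle

\section{Introduction}

For smooth hypersurfaces $X\subset\PP^n$ of degree three or four, there are simple criteria
for unirationality which involve no generality assumption. Let the ground field $K$ have
characteristic zero. A smooth cubic of dimension at least two is unirational once it has a
rational point (\cite{Kollar}), and a smooth quartic is unirational once it contains a plane
(see \cite[Thm.~1.1]{Massarenti}). If $K$ is algebraically closed, the latter criterion
covers all smooth quartics with $n\geq 7$.

For quintics there has been a wide gap between general and arbitrary smooth hypersurfaces.
Morin \cite{Morin} showed in 1938 that a \emph{general} complex quintic is unirational for
\begin{equation}\label{eq:morin}
n\geq 17 .
\end{equation}
This is the range in which it contains a $3$-plane, i.e.\ a linear subspace of dimension three.
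General quintics through a given $3$-plane were later treated by Conte, Marchisio and
Murre \cite{CMM}.

The results which apply to \emph{every} smooth quintic come from inductions on the degree $d$.
They are due to Predonzan (\cite{Predonzan}, see also \cite{CS}), to Harris, Mazur and
Pandharipande \cite{HMP}, and to Beheshti and Riedl \cite{BR}. All of them start from linear
subspaces far larger than a $3$-plane. For instance, the criterion of \cite{HMP} asks for a
subspace of dimension above $2.5\cdot 10^{20}$ when $d=5$ (see \cite{Brandes}). The closed
form of the bound in \cite{BR} is $n\geq 2^{d!}$, which reads $n\geq 2^{120}$ for quintics.
Cheng \cite{Cheng} recently obtained much better asymptotics, again for general
hypersurfaces, and he raises the problem of making the generality condition in such
constructions explicit.

In this paper we close the gap for quintics. Our first main result says that smoothness along
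the $3$-plane is the only condition needed.

\begin{theo}\label{thm1}
Let $K$ be a field of characteristic zero and let $X\subset\PP^n_K$ be a quintic hypersurface.
If the smooth locus of $X$ contains a $3$-plane defined over $K$, then $X$ is unirational over
$K$. More precisely, there is a dominant rational map $\PP^{n-1}_K\dashrightarrow X$ of degree
at most $48$.
\end{theo}

Together with a count of $3$-planes modulo two, this gives our second main result.

\begin{theo}\label{thm2}
Let $K$ be a field of characteristic zero. Every smooth quintic $X\subset\PP^n_K$ with
$n\geq 17$ is unirational over some extension of $K$ of odd degree. In particular, every smooth
complex quintic of dimension at least $16$ is unirational, and every smooth real quintic of
dimension at least $16$ is unirational over $\mathbb R$.

The same holds for singular quintics with $\dim\Sing(X)\leq n-18$.
\end{theo}

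The conclusion cannot be strengthened to stable rationality: according to Hotchkiss
\cite{Hotchkiss}, a very general complex quintic of any positive dimension is stably
irrational. On the other hand, we do not improve \eqref{eq:morin} itself, and we make no claim
that it is optimal.

The underlying construction is classical. Projection from the $3$-plane fibers $X$ in quartic
threefolds. To these we apply B.~Segre's construction with lines of contact order three
(\cite{Segre}, \cite[\S 9]{IM}); on $X$, they become the lines of contact order four used by
Morin. As in \cite{Predonzan} and \cite{HMP}, the necessary base change is given by conditions
which are linear in the parameters of the fibration. What has to be added is a proof that no
degeneration can spoil the construction. There are three issues: the rational component of
the base change must dominate the base, the conics of principal lines may split, and the
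fibers may be covered by lines. The first one is the main point, and it is settled in
Proposition~\ref{prop:dominant}.

The paper is organized as follows. Section~\ref{s:segre} develops Segre's construction for an
arbitrary quartic threefold with a smooth hyperplane section. Section~\ref{s:system} studies
the principal lines of the members of a base point free linear system of quartic surfaces.
We combine the two in Section~\ref{s:quintics} to obtain Theorem~\ref{thm1}, and we deduce
Theorem~\ref{thm2} in Section~\ref{s:proof}.

\begin{conv}
All fields have characteristic zero. Points, dimensions and irreducible components are taken
over an algebraic closure unless a field is specified. Rationality and unirationality always
refer to the ground field.
\end{conv}

\section{Segre's construction for quartic threefolds}\label{s:segre}

In this section the ground field is algebraically closed. Let $p$ be a smooth point of a
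hypersurface $V(g)$, and expand
\begin{equation}\label{eq:expand}
g(p+tw)=g(p)+t\,g_1(p,w)+t^2g_2(p,w)+\cdots .
\end{equation}
The tangent space at $p$ is identified with $\{w: g_1(p,w)=0\}/\langle p\rangle$. On this
space, $g_2(p,\cdot)$ induces a quadratic form, the \emph{second fundamental form}. Its radical
is the kernel of the differential of the Gauss map. By its definition, it is compatible with
passing to a hyperplane section which is smooth at $p$.

\begin{defi}
A line $\ell$ through a (possibly singular) point $p\in V(g)$ is \emph{principal at $p$} if
$g|_\ell$ vanishes to order at least three at $p$. We allow $g|_\ell\equiv 0$.
\end{defi}

At a smooth point, the principal lines are thus the zeroes of the second fundamental form.

\begin{lemm}\label{lem:gauss}
Let $S\subset\PP^3$ be a smooth quartic surface. Its second fundamental form is non-degenerate
at a general point, and it is the zero form at only finitely many points.
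\end{lemm}

\begin{proof}
The Gauss map is given by cubic forms without a common zero, so it is finite. In
characteristic zero, its restriction to any subvariety of $S$ is therefore an immersion at a
general point of that subvariety. Applying this to $S$ gives the first claim, and applying it
to the curves on $S$ gives the second.
\end{proof}

For the rest of this section we fix a quartic $Y=V(g)\subset\PP^4$ and a hyperplane $H$ such
that
\[
S=Y\cap H \quad\text{is a smooth quartic surface.}
\]
Then $Y$ is smooth along $S$. Hence $\Sing(Y)$ is finite and $Y$ is integral. If $Y$ is a cone,
i.e.\ if it has a point of multiplicity four, then it is a cone over $S$, and the vertex is its
only singular point.

\begin{lemm}\label{lem:lines}
If $Y$ is not a cone, then no line on $Y$ passes through a general point of $Y$.
\end{lemm}

\begin{proof}
Otherwise $Y$ is the union of an irreducible projective family of lines. If all these lines met
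the finite set $\Sing(Y)$, they would have a common point, and $Y$ would be a cone. So a
general member $m$ lies in the smooth locus of $Y$. Since the family covers $Y$, generic
smoothness shows that the global sections of the normal bundle $N_{m/Y}$ generate it at a
general point of $m$. Thus $\deg N_{m/Y}\geq 0$. But the sequence
\[
0\to N_{m/Y}\to\OO_m(1)^{\oplus 3}\to\OO_m(4)\to 0
\]
gives $\deg N_{m/Y}=-1$, a contradiction.
\end{proof}

Consider the principal lines of $Y$ along $S$:
\[
\Sigma=\{(p,m)\,:\,p\in S,\ m \text{ is a principal line of $Y$ at } p\}.
\]
Let $\Sigma^\circ\subset\Sigma$ be the open subset where $m\not\subset Y$. If
$(p,m)\in\Sigma^\circ$ and $m=\langle p,w\rangle$, then
\begin{equation}\label{eq:residual}
g(sp+tw)=t^3(b_0s+b_1t)\quad\text{with } (b_0,b_1)\neq(0,0).
\end{equation}
The fourth intersection point of $m$ with $Y$ defines the \emph{residual morphism}
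\[
\rho:\Sigma^\circ\to Y,\qquad (p,m)\mapsto b_1p-b_0w .
\]

\begin{prop}\label{prop:segre}
\leavevmode
\begin{enumerate}
\item[(a)] Every irreducible component of $\Sigma$ has dimension three and dominates $S$.
\item[(b)] If $Y$ is not a cone, then $\rho$ has dense image, and a general point of $Y$ has at
most $24$ preimages.
\end{enumerate}
\end{prop}

\begin{proof}
(a) The set $\Sigma$ is cut out by one equation in the $\PP^2$-bundle $\PP(T_Y|_S)$. Hence its
components have dimension at least three. By Lemma~\ref{lem:gauss}, the fibers of $\Sigma\to S$
are conics, except for finitely many which may be planes. So $\dim\Sigma=3$, and the preimage
of any proper closed subset of $S$ has dimension at most two.

(b) We use the same count of equations as in \cite[\S 1]{Cheng}. Let $q\in Y$ be general; in
particular $q\notin H$. In the notation of \eqref{eq:expand}, consider the equations
\begin{equation}\label{eq:three}
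g(p)=g_1(p,q)=g_2(p,q)=0
\end{equation}
for a point $p\in H\cong\PP^3$. They have degrees $4,3,2$, and there are only three of them, so
they have a solution. For each solution $p$, the line $m=\langle p,q\rangle$ is principal at
$p$, and $m\not\subset Y$ by Lemma~\ref{lem:lines}. Taking $w=q$ in \eqref{eq:residual}, we
find $b_1=g(q)=0$, whence $\rho(p,m)=q$. Conversely, every preimage of $q$ arises in this way.
By (a) the fiber over $q$ is finite, so B\'ezout's theorem bounds its cardinality by
$4\cdot3\cdot2=24$.
\end{proof}

\section{Principal lines in a linear system of quartic surfaces}\label{s:system}

The surface $S$ of Section~\ref{s:segre} is a K3 surface, so no component of $\Sigma$ is
unirational. The situation changes when $S$ moves in a linear system.

Let $P=\PP^3_K$, and let $f_1,\dots,f_r$ be quartic forms over $K$ such that
\begin{equation}\label{eq:bpf}
f_1,\dots,f_r \text{ have no common zero on } P .
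\end{equation}
The forms may be linearly dependent, but by \eqref{eq:bpf} their span has dimension at least
four. For $z\in Z=\PP^{r-1}_K$ we put
\[
A_z=z_1f_1+\dots+z_rf_r,\qquad S_z=V(A_z)\subset P .
\]
The linear subspace $Z_0=\{z: A_z=0\}$ is empty or of codimension at least four in $Z$.
By Bertini's theorem, $S_z$ is a smooth quartic surface for general $z$. The total space
\[
E=\{(p,z)\,:\,A_z(p)=0\}\subset P\times Z
\]
is the projectivization of a vector bundle of rank $r-1$ on $P$. Hence it is a rational variety
of dimension $r+1$, and it dominates both $P$ and $Z$.

Let $\FF$ be the variety of flags $(p,\ell)$, where $\ell\subset P$ is a line and $p\in\ell$.
It is rational of dimension five. Define
\[
M=\{(p,\ell,z)\,:\,A_z|_\ell\text{ vanishes to order}\geq 3\text{ at }p\}\subset\FF\times Z .
\]
For a fixed flag, these are three linear conditions on $z$. Let $U\subset\FF$ be the open
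subset on which they are independent. It is defined over $K$.

\begin{lemm}\label{lem:U}
The set $U$ is not empty.
\end{lemm}

\begin{proof}
By \eqref{eq:bpf} the morphism $\varphi=(f_1:\dots:f_r)$ is finite, hence an immersion at a
general point. Choose a general $(p,z)\in E$. Then $\varphi$ is an immersion at $p$, the
surface $S_z$ is smooth, and its second fundamental form at $p$ is non-degenerate by
Lemma~\ref{lem:gauss}. So there is a line $\ell\ni p$ such that $A_z|_\ell$ vanishes to order
exactly two at $p$. As $\varphi$ is an immersion at $p$, another member of the system vanishes
to order exactly one on $\ell$ at $p$. By \eqref{eq:bpf}, a third member does not vanish at $p$.
Thus $(p,\ell)\in U$.
\end{proof}

Let $M^\circ$ be the preimage of $U$ in $M$. It is the projectivization of a vector bundle of
rank $r-3\geq 1$ on $U$. Consequently
\begin{equation}\label{eq:M}
M^\circ\text{ is rational over $K$, and } \dim M^\circ=r+1=\dim E .
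\end{equation}
A priori, the principal lines of a general $S_z$ might all belong to flags outside $U$. In that
case $M^\circ$ would only see degenerate members of the system. We now exclude this for
every system satisfying \eqref{eq:bpf}. The estimate \eqref{eq:sing} below is a variant of the
Bertini lemma used in \cite{HMP}.

\begin{prop}\label{prop:dominant}
The projection $M^\circ\to E$, $(p,\ell,z)\mapsto(p,z)$, is dominant of degree at most two.
\end{prop}

\begin{proof}
Let $T\subset Z$ be the closure of the image of $M^\circ$, and let $c$ be its codimension.
Write $M_z\subset\FF$ for the fiber of $M$ over $z$. By \eqref{eq:M},
\begin{equation}\label{eq:big}
\dim M_z\geq (r+1)-(r-1-c)=c+2
\end{equation}
for all $z$ in the image of $M^\circ$. Since $M\to Z$ is proper, \eqref{eq:big} holds for all
$z\in T$ by semicontinuity. We claim that $c=0$.

As $\dim\FF=5$, we have $c\leq 3$. If $c=3$, then $M_z=\FF$ for all $z\in T$. This means
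$T\subset Z_0$, which is impossible for reasons of codimension.

Suppose that $c\in\{1,2\}$. A general linear subspace $L\subset Z$ of dimension $c$ misses
$Z_0$ and meets $T$, say in the point $z$. By Bertini's theorem, the base scheme $B\subset P$
of the subsystem $L$ is smooth of codimension $c+1$. It is defined by $A_z$ and $c$ further
quartic forms. The differentials of these $c+1$ forms are thus independent along $B$, so
$B\cap\Sing(S_z)=\emptyset$. Hence the $c$ further forms have no common zero on $\Sing(S_z)$,
and we obtain
\begin{equation}\label{eq:sing}
\dim\Sing(S_z)\leq c-1 .
\end{equation}
The flags $(p,\ell)$ with $p\in\Sing(S_z)$ therefore form a set of dimension at most $c+1$.
It remains to bound the part of $M_z$ over the smooth locus of $S_z$.
\begin{itemize}
\item Let $c=2$. Principal lines are tangent lines, so this part has dimension at most $3=c+1$.
\item Let $c=1$. By \eqref{eq:sing}, the surface $S_z$ has isolated singularities, so it is an
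integral quartic. Its Gauss map is not constant, since $S_z$ is not a plane. Hence the second
fundamental form is the zero form at most along a curve. Over such points there is a pencil of
principal lines, and over the other smooth points there are at most two. So this part has
dimension at most $2=c+1$.
\end{itemize}
In both cases $\dim M_z\leq c+1$, contradicting \eqref{eq:big}. This proves $c=0$.

For general $z$, the fiber of $M^\circ$ over $z$ is therefore a surface. By
Lemma~\ref{lem:gauss}, the fibers of $M_z\to S_z$ have at most two points, apart from finitely
many which are curves. Hence this surface dominates $S_z$, with degree at most two. The
proposition follows.
\end{proof}

\section{Quintics containing a $3$-plane}\label{s:quintics}

Let $X=V(f)\subset\PP^n_K$ be a quintic whose smooth locus contains the $3$-plane $P$.
Since $\Sing(X)$ misses $P$, it has dimension at most $n-4$. In particular, $X$ is geometrically
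integral.

Put $r=n-3$ and choose coordinates $x_0,\dots,x_3,z_1,\dots,z_r$ over $K$ such that
$P=V(z_1,\dots,z_r)$. We can write
\[
f=F_1(x,z)+\dots+F_5(x,z),\qquad F_1=z_1f_1(x)+\dots+z_rf_r(x),
\]
with $F_j$ of bidegree $(5-j,j)$. The smoothness of $X$ along $P$ is exactly condition
\eqref{eq:bpf}. So Section~\ref{s:system} applies, and we keep its notation.

For $z$ in the affine chart $Z'=\{z_r=1\}\subset Z$, consider the quartic $Y_z\subset\PP^4$
given in the coordinates $(x:y)$ by
\[
f(x,yz)/y=F_1(x,z)+yF_2(x,z)+\dots+y^4F_5(x,z)=0 .
\]
Its section by the hyperplane $y=0$ is $S_z$. Let $\mathcal Y\subset\PP^4\times Z'$ be the total
space. The morphism
\begin{equation}\label{eq:birational}
\mathcal Y\to X,\qquad ((x:y),z)\mapsto(x:yz),
\end{equation}
restricts to an isomorphism from $\mathcal Y\cap\{y\neq0\}$ onto $X\cap\{z_r\neq 0\}$. These
open sets are dense, so $\mathcal Y$ is geometrically integral and birational to $X$.

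\subsection{Proof of Theorem~\ref{thm1}}

Having a point of multiplicity at least four is a closed condition on $z\in Z'$. Hence either
the geometric generic fiber of $\mathcal Y\to Z'$ is a cone, or a general $Y_z$ is not a cone.

\subsubsection{The generic fiber is a cone}
The vertex is the only singular point of the generic fiber, so it is defined over the function
field $K(Z)$. Projection from the vertex shows that $\mathcal Y$ is birational over $K$ to
$E\times\PP^1$. Thus $X$ is even rational.

\subsubsection{A general fiber is not a cone}
By Lemma~\ref{lem:gauss} and Proposition~\ref{prop:dominant}, there is a dense open subset
$E'\subset E$, defined over $K$, such that each $(p,z)\in E'$ has the following properties:
\begin{enumerate}
\item[(i)] $z\in Z'$, the quartic surface $S_z$ is smooth, and $Y_z$ is not a cone;
\item[(ii)] the second fundamental form of $S_z$ at $p$ is non-degenerate;
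\item[(iii)] $(p,z)$ lies in the image of $M^\circ$.
\end{enumerate}
Let $M'\subset M^\circ$ be the preimage of $E'$, and set
\[
W=\{(p,\ell,z,m)\,:\,(p,\ell,z)\in M',\ m\text{ is a principal line of $Y_z$ at }p\}.
\]
This is a divisor in a $\PP^2$-bundle over $M'$. By (ii), all its fibers are conics, so every
component of $W$ dominates $M'$.

We first show that \emph{every geometric component of $W$ is defined over $K$ and rational of
dimension $n-1$}. Let $C$ be the generic fiber of $W\to M'$, a plane conic over the field
$K(M')$. A principal line of $S_z$ is also a principal line of $Y_z$, so $m=\ell$ gives a
$K(M')$-rational point of $C$. By (ii), the line $\PP(T_pS_z)$ meets $C$ in two distinct points,
one of which is $\ell$. Hence $\ell$ is a smooth point of $C$, and there are two possibilities.
\begin{itemize}
\item The conic $C$ is smooth. Having a rational point, it is isomorphic to $\PP^1$.
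\item The conic $C$ is geometrically a pair of distinct lines. Exactly one of them contains the
rational point $\ell$, so both are defined over $K(M')$.
\end{itemize}
In either case, each component of $W$ is birational over $K$ to $M'\times\PP^1$. By
\eqref{eq:M}, this variety is rational of dimension $r+2=n-1$.

Next we show that \emph{one of these components dominates $X$}. Let $W^\circ\subset W$ be the
open subset where $m\not\subset Y_z$. The residual point \eqref{eq:residual} defines a
$K$-morphism
\[
\psi:W^\circ\to\mathcal Y .
\]
Fix $z$ in the image of $E'$, and let $\Sigma_z$ and $\rho_z$ be attached to the pair
$(Y_z,S_z)$ as in Section~\ref{s:segre}. The fiber $E'_z$ is a dense open subset of $S_z$. By
Proposition~\ref{prop:segre}(a), its preimage $\Sigma'_z$ is dense in $\Sigma_z$. By (iii), the
map $W_z\to\Sigma'_z$ which forgets $\ell$ is surjective, and by (ii) its fibers have at most
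two points. On $W^\circ_z$, the morphism $\psi$ is this map followed by $\rho_z$.

In view of (i), Proposition~\ref{prop:segre}(b) now shows that $\psi(W^\circ_z)$ is dense in
$Y_z$, and that a general point of $Y_z$ has at most $2\cdot 24=48$ preimages. Since this holds
for general $z$, the image of $\psi$ is dense in the irreducible variety $\mathcal Y$. Hence one
of the components of $W$ dominates $\mathcal Y$, with degree at most $48$. Composing with
\eqref{eq:birational} completes the proof. \qed

\subsection{First applications}

Theorem~\ref{thm1} applies to quintics which are far from general, and its hypothesis can be
read off from the equation.

\begin{example}
Let $\phi$ be a form over $K$ defining a smooth quintic surface in $\PP^3$, and let $h$ be an
arbitrary quintic form in $s\geq0$ further variables. Consider
\[
X:\ \phi(u_0,\dots,u_3)-\phi(v_0,\dots,v_3)+h(w_1,\dots,w_s)=0\quad\text{in }\PP^{7+s}_K .
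\]
This quintic contains the $3$-plane $\{u=v,\ w=0\}$ and is smooth along it. The associated
linear system is spanned by the four partial derivatives of $\phi$, so it has the smallest
dimension allowed by \eqref{eq:bpf}. Nevertheless $X$ is unirational over $K$ by
Theorem~\ref{thm1}, for every such $\phi$ and $h$.
\end{example}

\begin{cor}
Let $K$ be the function field of a complex curve. Every smooth quintic $X\subset\PP^n_K$ with
$n\geq 73$ is unirational over $K$.
\end{cor}

\begin{proof}
By the Tsen--Lang theorem \cite{Lang}, forms of degrees $d_1,\dots,d_k$ over $K$ in more than
$d_1+\dots+d_k$ variables have a non-trivial common zero. Suppose that $f$ vanishes on a
subspace of $K^{n+1}$ of dimension $j\leq 3$. To enlarge it, we need a non-zero vector in a
complementary subspace which satisfies at most $15,10,6,3,1$ equations of degrees $1,2,3,4,5$,
respectively. The degrees add up to at most $70$, while there are $n+1-j\geq 71$ variables.
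Hence $X$ contains a $3$-plane over $K$, and Theorem~\ref{thm1} applies.
\end{proof}

\section{Proof of Theorem~\ref{thm2}}\label{s:proof}

It remains to find a $3$-plane. The following parity statement is a special case of a result of
Debarre and Manivel \cite{DM}. We include the short computation.

\begin{lemm}\label{lem:odd}
Every quintic form on $\PP^{17}_K$ vanishes on a $3$-plane defined over an extension of $K$ of
odd degree.
\end{lemm}

\begin{proof}
Let $G$ be the Grassmannian of $3$-planes in $\PP^{17}_K$, with tautological subbundle
$\mathcal S$ of rank four. The form defines a section of $\operatorname{Sym}^5\mathcal S^\vee$
whose zero scheme $\Phi$ parametrizes the $3$-planes in question. Both the rank of this bundle
and the dimension of $G$ equal $56$. The localized top Chern class \cite[\S 14.1]{Fulton} is
therefore a zero-cycle class on the $K$-scheme $\Phi$, of degree
\[
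N=\int_G c_{56}(\operatorname{Sym}^5\mathcal S^\vee).
\]
If $N$ is odd, then $\Phi$ has a closed point of odd degree, and we are done.

Let $t_1,\dots,t_4$ be the Chern roots of $\mathcal S^\vee$. The class of a point is the Schur
polynomial of the partition $(14,14,14,14)$. Hence $N$ is the coefficient of
$t_1^{17}t_2^{16}t_3^{15}t_4^{14}$ in
\[
\prod_{i<j}(t_i-t_j)\cdot\prod_{a_1+\dots+a_4=5}(a_1t_1+\dots+a_4t_4),
\]
where the $a_i$ are non-negative integers. Either one or three of them are odd. Each parity
pattern with one odd entry occurs ten times, and each pattern with three odd entries occurs four
times. Modulo $2$, the second product is thus
\[
(t_1t_2t_3t_4)^{10}\,R(t_1^4,t_2^4,t_3^4,t_4^4),\qquad\text{where }
R=\prod_{i<j<k}(t_i+t_j+t_k).
\]
All exponents in the first product are at most three. Comparing exponents modulo four, we see
that only its monomial $t_1^3t_2^2t_3$ contributes. So $N$ is congruent to the coefficient of
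$t_1t_2t_3t_4$ in $R$. This coefficient counts the permutations of four letters without fixed
points, and there are nine of them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $n\geq 17$, and assume that $\Sing(X)$ is empty or of dimension at most $n-18$. Since $K$ is
infinite, there is a linear subspace $\PP^{17}_K\subset\PP^n_K$ disjoint from $\Sing(X)$. Apply
Lemma~\ref{lem:odd} to the restriction of $f$ to this subspace. We obtain an extension $K'/K$ of
odd degree and a $3$-plane over $K'$ in the smooth locus of $X$. By Theorem~\ref{thm1}, the
quintic $X$ is unirational over $K'$. If $K$ is algebraically closed or real closed, then $K'=K$.
\end{proof}

\begin{rem}
For $n\leq16$ the Grassmannian of $3$-planes has dimension less than $56$, so a general quintic
contains none. Thus Theorem~\ref{thm2} covers the whole range in which Theorem~\ref{thm1} can be
applied to all smooth quintics.
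\end{rem}

\end{document}
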